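\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{quoted}{Theorem A}
\def\R{\mathbb R}\def\C{\mathbb C}\def\S{\mathbb S}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cF{\mathcal F}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cW{\mathcal W}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\bj{\mathbf j}\def\ep{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Isolated singularities of prescribed curvature]{Isolated singularities of hypersurfaces of prescribed curvature and Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35J96, 53C42}
\keywords{Isolated singularities, convex hypersurfaces, Monge-Amp\`ere equation, prescribed curvature.}

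\begin{abstract}
We classify the embedded isolated singularities of locally convex hypersurfaces of prescribed, real analytic, positive extrinsic curvature in two settings: arbitrary real analytic Riemannian three-manifolds, and space forms of arbitrary dimension $n+1$. The curvature may depend on the point and on the unit normal. In both settings, the limit unit normal gives a bijection onto the analytic, strictly convex, closed hypersurfaces of $\S^n$. We also classify, in every dimension, the isolated singularities of convex solutions to $\det D^2z=\varphi(x,z,Dz)$ for analytic $\varphi>0$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the local structure of a hypersurface of prescribed positive curvature near an isolated point where it fails to be $C^1$. G\'alvez, Jim\'enez and Mira \cite[Theorem 5]{GJM} classified the embedded singularities of this kind in $\R^3$, $\S^3$ and $\mathbb H^3$, when the curvature is an analytic function of the point. They showed that these singularities correspond bijectively to the regular, analytic, strictly convex Jordan curves of $\S^2$. Earlier cases are in \cite{GaMi,GHM,GJM2}.

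We have two goals. The first is to replace the space form by any analytic three-manifold. The second is to classify the singularities in space forms of every dimension.

Let $M^{n+1}$, $n\geq2$, be a real analytic Riemannian manifold. Fix $p_0\in M$, and identify the unit sphere of $T_{p_0}M$ with $\S^n$. Let $\cK$ be a positive analytic function on the unit tangent bundle of a neighborhood of $p_0$. We denote by $\cA_1$ the class of germs of locally convex hypersurfaces that have an embedded isolated singularity at $p_0$, and whose extrinsic (Gauss-Kronecker) curvature at a point $q$ with unit normal $N$ is $\cK(q,N)$; see Definition \ref{def:sing}. We denote by $\cA_2$ the class of analytic hypersurfaces of $\S^n$ that have definite second fundamental form and bound a convex body contained in an open hemisphere. For $n=2$, these are the regular analytic Jordan curves of nowhere zero geodesic curvature.

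\begin{theorem}\label{main}
Assume one of the following conditions:
\begin{enumerate}
\item[(a)] $n=2$, and the analytic metric of $M$ is arbitrary;
\item[(b)] $n\geq2$ is arbitrary, and $M$ has constant curvature.
\end{enumerate}
Then taking the limit unit normal at $p_0$ defines a bijection from $\cA_1$ onto $\cA_2$.

Moreover, even if neither (a) nor (b) holds, each element of $\cA_2$ is the limit unit normal of some element of $\cA_1$.
\end{theorem}

The theorem of \cite{GJM} is the case in which (a) and (b) both hold and $\cK$ does not depend on $N$. Case (b) comes from the following result. Here $\cW$ is the class of convex bodies of $\R^n$ whose boundary is analytic and has positive curvature.

\begin{theorem}\label{mainpde}
Let $n\geq 2$, and let $\varphi>0$ be analytic near $\{(0,0)\}\times\R^n\subset\R^n\times\R\times\R^n$. Consider the germs at the origin of convex functions $z$, with $z(0)=0$, that are not differentiable at $0$ and are smooth solutions to
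\begin{equation}\label{pure}
\det D^2z=\varphi(x,z,Dz)
\end{equation}
for $x\neq0$. Then the subdifferential $z\mapsto\partial z(0)$ is a bijection from this class onto $\cW$. For each such $z$, the function $z(\rho\theta)/\rho$ of $(\theta,\rho)\in\S^{n-1}\times(0,\ep)$ extends analytically across $\rho=0$.
\end{theorem}

For $n=2$ this classification is the main result of \cite{GJM2}, where the possibility of treating higher dimensions is raised. For $n\geq3$, the closest results concern the regularity of $\partial z(0)$, which is the coincidence set of a dual obstacle problem. Savin \cite{Sav} proved that its boundary is $C^{1,1}$ and uniformly convex when $\varphi=1$. For $\varphi=\varphi(Dz)$, Huang, Tang and Wang \cite{HTW} proved that $z(\rho\theta)/\rho$ is smooth up to $\rho=0$, and analytic in $\theta$ when $\varphi$ is analytic. For general $\varphi$, Jin, Tu and Xiong \cite{JTX} proved $C^{2,\beta}$ regularity of the boundary. Entire solutions with one singularity and $\varphi=1$ were classified in \cite{Jor,JiXi}.

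To our knowledge, for $n\geq3$ it was not known which bodies occur as $\partial z(0)$, nor whether $\partial z(0)$ determines $z$. Even the analyticity of its boundary seems to be new for general $\varphi$, and this generality is needed in Theorem \ref{main}. The proofs of Theorem \ref{mainpde} and of case (b) rely on two theorems from the preprint \cite{JTX}, stated below as Theorem A. Case (a) does not use them.

In Section \ref{sec:graph} we show that an embedded isolated singularity in any $M$ is a graph contained in a convex cone. In Section \ref{sec:cauchy} we solve a singular Cauchy problem, and obtain for each $W\in\cW$ a unique solution that is analytic in polar coordinates. Sections \ref{sec:two} and \ref{sec:high} prove that every singularity is of this type, under (a) and (b) respectively; they are independent of each other. Section \ref{sec:class} completes the classification.

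\section{Embedded isolated singularities and graphs}\label{sec:graph}

Let $\mathbb D$ be the closed unit ball of $\R^n$, and $\mathbb D^*=\mathbb D\setminus\{0\}$.

\begin{definition}\label{def:sing}
The class $\cA_1$ consists of the germs at $p_0$ of the sets $\Sigma=\psi(\mathbb D)$, where $\psi:\mathbb D\to M$ is continuous and injective, $\psi(0)=p_0$, and:
\begin{enumerate}
\item $\psi$ is a smooth immersion on $\mathbb D^*$, with a unit normal $N$ for which the second fundamental form $II$ is positive definite;
\item $\det II/\det I=\cK(\psi,N)$ on $\mathbb D^*$;
\item $\Sigma$ is not a $C^1$ hypersurface around $p_0$.
\end{enumerate}
The \emph{limit unit normal} $\sigma\subset\S^n$ of $\Sigma$ is the set of limit points of $N$ at the puncture.
\end{definition}

When $n=2$, condition (1) only fixes the orientation, since $\cK>0$.

{\bf Convention:} We use coordinates $X=(x,x_{n+1})\in\R^n\times\R$ centered at $p_0$. In general they are normal coordinates. If $M$ has constant curvature $c$, we use instead the projective coordinates in which the metric is
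$$\frac{|dX|^2}{1+c|X|^2}-\frac{c\,\langle X,dX\rangle^2}{(1+c|X|^2)^2}$$
and geodesics are straight lines. In either case the metric is Euclidean at the origin, the Christoffel symbols $\Gamma$ vanish there, and $X(q)$ is a positive multiple of $\exp_{p_0}^{-1}q$. We are free to rotate these coordinates.

The next proof uses the classical device of sweeping a domain by geodesics; compare \cite[Section 2]{GJM}.

\begin{lemma}\label{lem:graph}
Let $\Sigma\in\cA_1$, and put $\cC=\{X:\langle X,\nu\rangle\geq0\text{ for all }\nu\in\sigma\}$.
\begin{enumerate}
\item The cone $\cC$ has non-empty interior, and contains $\Sigma$ near $p_0$.
\item If $e_{n+1}$ is interior to $\cC$, then near $p_0$ the set $\Sigma$ is the graph of a continuous function $z(x)$ defined around $0$. For $x\neq0$, $z$ is smooth, $Dz$ is bounded, and $N$ points upwards.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a small strongly convex ball $B$ centered at $p_0$ and disjoint from $\psi(\partial\mathbb D)$. Write $[a,y]$ for its geodesic segments. Let $\Sigma_0$ be the component of $\psi(\mathbb D^*)\cap B$ that contains the image of a small punctured ball. It is a connected, properly embedded hypersurface of $B\setminus\{p_0\}$, which is simply connected because $n+1\geq3$. Hence $\Sigma_0$ separates $B\setminus\{p_0\}$ into two components. Let $\Omega$ be the one into which $N$ points.

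Fix $a\in\Omega$. The set $\ell=\{y\in B:p_0\in[a,y]\}$ is a geodesic arc, so $\Omega\setminus\ell$ is connected. The set of those $y\in\Omega\setminus\ell$ with $[a,y]\subset\Omega$ is open and contains $a$. It is also closed in $\Omega\setminus\ell$. Otherwise, a limit segment would lie in $\Omega\cup\Sigma_0$ and touch $\Sigma_0$ at an interior point. This cannot happen: since $II>0$, a geodesic tangent to $\Sigma_0$ lies locally outside $\overline\Omega$, except at the point of tangency.

Therefore $[a,y]\subset\Omega$ for all $y\in\Omega\setminus\ell$. By continuity, $[a,q]\subset\overline\Omega$ for all $q\in\Sigma_0$, and so $\langle\exp_q^{-1}a,N(q)\rangle\geq0$. Letting $q\to p_0$ gives $a\in\cC$. Thus $\overline\Omega\subset\cC$, which proves (1).

If $e_{n+1}$ is interior to $\cC$, then $\langle\nu,e_{n+1}\rangle>0$ on the compact set $\sigma$. Hence there is a small coordinate cylinder $Z$ around $p_0$, with $\Sigma\cap Z\subset\Sigma_0\cup\{p_0\}$, in which $\langle N,\partial_{n+1}\rangle$ has a positive lower bound. An upward vertical segment in $Z\setminus\{p_0\}$ enters $\Omega$ transversally each time it meets $\Sigma$, so it meets $\Sigma$ at most once. After shrinking $Z$, its axis meets $\Sigma$ only at $p_0$. The vertical projection is then injective on $\Sigma\cap Z$, and (2) follows from invariance of domain and the lower bound for $\langle N,\partial_{n+1}\rangle$.
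\end{proof}

For a graph $X=(x,z(x))$, let $\vartheta=dx_{n+1}-dz$ be its conormal. The second fundamental form for the upward normal is $|\vartheta|^{-1}(D^2z+A)$, where $A_{ij}=\vartheta(\Gamma(X_i,X_j))$. So conditions (1) and (2) of Definition \ref{def:sing} become
\begin{equation}\label{MA}
\det\big(D^2z+A(x,z,Dz)\big)=\varphi(x,z,Dz),\qquad D^2z+A>0,
\end{equation}
with $\varphi=\cK\,|\vartheta|^n\det I$. Both $A$ and $\varphi>0$ are analytic near $\{(0,0)\}\times\R^n$, and
\begin{equation}\label{A0}
A(0,0,\cdot)=0.
\end{equation}
If $M$ has constant curvature, then $\Gamma(V,V)$ is parallel to $V$ for every $V$, and so $A\equiv0$.

A \emph{singular solution} of \eqref{MA} is a continuous function $z$ on a ball around $0$, with $z(0)=0$, that solves \eqref{MA} smoothly for $x\neq0$, and whose gradient is bounded but has no limit at $0$. The function in Lemma \ref{lem:graph} is a singular solution, and the graph of any singular solution belongs to $\cA_1$. The \emph{limit gradient} $\gamma$ is the set of limit points of $Dz$ at $0$. It is related to the limit unit normal by
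\begin{equation}\label{sigmagamma}
\sigma=\Big\{\frac{(-y,1)}{\sqrt{1+|y|^2}}:y\in\gamma\Big\}.
\end{equation}
Since $A(x,z,Dz)$ is bounded, $z+C|x|^2$ is locally convex for $x\neq0$ when $C$ is large. It is then convex on the whole ball, because segments that avoid the origin are dense. If $A\equiv0$ we may take $C=0$.

\section{The Cauchy problem at the singularity}\label{sec:cauchy}

In this section $n\geq2$, and $A,\varphi$ are any analytic coefficients as above that satisfy \eqref{A0}. Recall that a $1$-homogeneous function $h$ is the support function of some $W\in\cW$ if and only if, for $x\neq0$, it is analytic and $D^2h(x)$ is positive definite on $x^\perp$. In that case $Dh(\S^{n-1})=\partial W$; see \cite[Section 2.5]{Sch}.

\begin{definition}
A solution $z$ to \eqref{MA} on a punctured ball is \emph{conical}, with body $W\in\cW$, if $z(\rho\theta)/\rho$ extends analytically to a neighborhood of $\S^{n-1}\times\{0\}$, and its value at $\rho=0$ is the support function of $W$.
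\end{definition}

\begin{theorem}\label{th:cauchy}
For each $W\in\cW$ there is exactly one germ of conical solution to \eqref{MA} with body $W$. It is a singular solution, and its limit gradient is $\partial W$.
\end{theorem}

Around the direction $e_n$ we write
\begin{equation}\label{zeta}
x=r(\xi,1),\qquad z=r\,\zeta(\xi,r),\qquad \xi\in\R^{n-1}.
\end{equation}
The change from $(\xi,r)$ to $(\theta,\rho)$ is an analytic diffeomorphism across $r=0$. We have
\begin{equation}\label{grad}
Dz=\big(D_\xi\zeta,\ \zeta+r\zeta_r-\langle\xi,D_\xi\zeta\rangle\big).
\end{equation}
By \eqref{A0}, the matrix $A(x,z,Dz)$ is $r$ times an analytic function of $(r,\xi,\zeta,D_\xi\zeta,\zeta_r)$. Hence, in the frame $\{re_1,\dots,re_{n-1},(\xi,1)\}$, the form $D^2z+A$ has matrix $r\mathcal M$, where
\begin{equation}\label{matrix}
\mathcal M=\begin{pmatrix}\zeta_{ij}+r^2a_{ij}&\zeta_{ri}+ra_i\\ \zeta_{rj}+ra_j&\zeta_{rr}+\frac2r\zeta_r+a_0\end{pmatrix}.
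\end{equation}
The functions $a_{ij},a_i,a_0$ are analytic in those same variables, and vanish if $A\equiv0$. The frame has determinant $r^{n-1}$, so the equation is $\det\mathcal M=r^{n-2}\varphi$. Where the upper left block is positive definite, this forces $\mathcal M>0$, and we can solve for the last entry:
\begin{equation}\label{fuchs}
\zeta_{rr}+\frac2r\zeta_r=G\big(r,\xi,\zeta,D_\xi\zeta,D^2_\xi\zeta,\zeta_r,D_\xi\zeta_r\big).
\end{equation}
The function $G$ is analytic near every point with $r=0$ and $D^2_\xi\zeta>0$.

Equation \eqref{fuchs} is of Fuchsian type, and the next lemma is in the spirit of \cite{BaGo}. We give a direct proof.

\begin{lemma}\label{lem:fuchs}
Let $h_0(\xi)$ be analytic near $0$, with $D^2h_0(0)>0$.
\begin{enumerate}
\item Equation \eqref{fuchs} has a solution that is analytic near $(0,0)$ and satisfies $\zeta(\cdot,0)=h_0$.
\item Let $\zeta$ solve \eqref{fuchs} for small $|\xi|$ and small $r>0$. Suppose that $\zeta$ and $\zeta_r$ extend to continuous functions on $\{\xi\in\C^{n-1}:|\xi|<d\}\times[0,d)$ that are holomorphic in $\xi$, and that $\zeta(\cdot,0)=h_0$. Then $\zeta$ agrees near $(0,0)$ with the solution in (1).
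\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\zeta=h_0+\eta$ with $\eta=\sum_{k\geq2}\eta_k(\xi)r^k$, and let $\widetilde G$ be the right hand side of \eqref{fuchs} expressed in terms of $\eta$. The equation says that $k(k+1)\eta_k$ is the coefficient of $r^{k-2}$ in $\widetilde G$. This coefficient only involves $\eta_2,\dots,\eta_{k-1}$, so there is a unique formal solution.

Let $\widehat G$ be obtained from $\widetilde G$ by taking absolute values of its Taylor coefficients. By the Cauchy-Kovalevskaya theorem, $\widehat\eta_{rr}=\widehat G$ has an analytic solution with zero Cauchy data. Its coefficients obey the analogous recursion, with $k(k-1)$ in place of $k(k+1)$. By induction $\widehat\eta$ majorizes $\eta$, which therefore converges.

(2) For real $\xi$ we have $(r^2\zeta_r)_r=r^2G$, with $G$ bounded near $(0,0)$. Thus $\zeta_r(\cdot,0)=0$, and
$$\zeta_r=\int_0^r\frac{\tau^2}{r^2}\,G\,d\tau,\qquad \zeta=h_0+\int_0^r\zeta_r\,d\tau .$$
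After reducing $d$, these identities hold for complex $\xi$ as well. Let $f$ be the difference of the two solutions, and set $m(t,r)=\sup_{|\xi|<t}(|f|+|D_\xi f|+|f_r|)$. Since $G$ is locally Lipschitz, Cauchy's estimates give
$$m(t,r)\leq\frac{C}{t'-t}\int_0^rm(t',\tau)\,d\tau,\qquad t<t'\leq d/2 .$$
Iterating this $k$ times between $d/4$ and $d/2$, as in Ovsyannikov's method, we get $m(d/4,r)\leq C'(4Ckr/d)^k/k!$. For small $r$ this tends to $0$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cauchy}]
Let $h$ be the support function of $W$. Apply Lemma \ref{lem:fuchs} with $h_0=h(\cdot,1)$ around each direction, after a rotation of $\R^n$. By (2), the local solutions agree where they overlap near $\rho=0$. By compactness of $\S^{n-1}$ they define a conical solution on a punctured ball, and (2) also gives its uniqueness. By \eqref{grad}, $Dz(\rho\theta)\to Dh(\theta)$ uniformly as $\rho\to0$. So the limit gradient is $\partial W$.
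\end{proof}

\section{The limit unit normal in three-manifolds}\label{sec:two}

\begin{theorem}\label{th:two}
Let $n=2$ and $\Sigma\in\cA_1$. Then the function $z$ in Lemma \ref{lem:graph} is conical.
\end{theorem}

We follow \cite{GJM2,GJM} in using conformal parameters for $II$, and Claims \ref{c:ext} and \ref{c:curv} adapt arguments from those papers. They exclude the parabolic conformal type by means of a structural condition of Heinz and Beyerstedt, which we do not have for a general metric. We replace it by Claim \ref{c:annulus}. The regularity of the limit curve will come from the cone $\cC$.

\begin{proof}
Parametrize $\Sigma\setminus\{p_0\}$ as $\psi(u,v)$, where $w=u+iv$ is conformal for $II$ and $J:=\langle N\times\psi_u,\psi_v\rangle>0$. Put $k=\sqrt{\cK(\psi,N)}$. Then $II=kJ|dw|^2$, which amounts to
\begin{equation}\label{CR}
\nabla_uN=k\,N\times\psi_v,\qquad\nabla_vN=-k\,N\times\psi_u.
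\end{equation}
These equations express that $(\psi,N)$ is a pseudoholomorphic curve in the sense of Labourie \cite{Lab}. Differentiating them, and denoting the curvature tensor by $\mathrm{Rm}$, we obtain
\begin{align*}
\nabla_u\psi_u+\nabla_v\psi_v&=\nabla_u(N/k)\times\nabla_vN-\nabla_v(N/k)\times\nabla_uN+k^{-1}N\times\mathrm{Rm}(\psi_u,\psi_v)N,\\
\nabla_u\nabla_uN+\nabla_v\nabla_vN&=\nabla_u(kN)\times\psi_v-\nabla_v(kN)\times\psi_u.
\end{align*}
Now regard $\psi$ and $N$ as $\R^3$-valued, using our coordinates. Then
\begin{equation}\label{system}
\Delta(\psi,N)=H(\psi,N,D\psi,DN),
\end{equation}
where $H$ is a quadratic form in $(D\psi,DN)$ with coefficients analytic in $(\psi,N)$. Together with \eqref{CR}, this gives
\begin{equation}\label{quad}
|DN|\leq C|D\psi|,\qquad|\Delta\psi|\leq C|D\psi|^2.
\end{equation}

By uniformization, a punctured neighborhood of $p_0$ in $\Sigma$ is conformally either $\{v>0\}/2\pi\Z$, with $\psi\to0$ as $v\to\infty$, or $S_R=\{0<v<R\}/2\pi\Z$, with $\psi\to0$ as $v\to0$.

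\begin{claim}\label{c:annulus}
The first possibility does not occur.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:annulus}]
Suppose that it does. For large $v$, \eqref{quad} gives $\Delta|\psi|^2\geq|D\psi|^2$. The bounded function $m(v)=\int_0^{2\pi}|\psi|^2du$ then satisfies $m''\geq\int_0^{2\pi}|D\psi|^2du$. Hence this last integral tends to $0$ along some sequence $v_j\to\infty$. By \eqref{quad}, so does the oscillation of $N$ on $v=v_j$.

These circles project to Jordan curves that surround the origin and shrink to it. Along them, the gradient of the convex function $\widetilde z=z+C|x|^2$ has oscillation tending to $0$. By monotonicity of the gradient along rays, $\partial\widetilde z(0)$ lies in the convex hull of the gradient image of each curve. So $\partial\widetilde z(0)$ is a point, and $Dz$ has a limit at $0$. This is a contradiction.
\end{proof}

\begin{claim}\label{c:ext}
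The map $(\psi,N)$ extends analytically across $v=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:ext}]
The map $\psi$ is continuous up to $v=0$, vanishes there, and satisfies $|\Delta\psi|\leq C|D\psi|^2$. By Heinz's boundary regularity theorem \cite{He}, these properties imply that $\psi$ is $C^{1,\alpha}$ up to $v=0$. By \eqref{CR}, $N$ is Lipschitz, and then $C^{1,\alpha}$. Applying alternately the Schauder estimates to $\psi$ and \eqref{CR} to $N$, we find that both are smooth up to $v=0$.

Since $\Gamma$ vanishes at the origin, \eqref{CR} shows that $\psi=0$ and $N_v=0$ on $v=0$. A smooth solution of the analytic system \eqref{system} with these Dirichlet and Neumann conditions is analytic up to the boundary, by \cite[Theorem 3]{Mu}.
\end{proof}

The limit unit normal is thus the analytic curve $\sigma(u)=N(u,0)$. It is not constant, because $Dz$ has no limit at $0$. By \eqref{CR},
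\begin{equation}\label{tau}
\tau(u):=\psi_v(u,0)=-k^{-1}\sigma\times\sigma'.
\end{equation}

\begin{claim}\label{c:curv}
If $\sigma'(u_0)\neq0$, then $\det(\sigma,\tau',\tau)=k^{-2}\det(\sigma,\sigma'',\sigma')>0$ at $u_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:curv}]
The equality follows from \eqref{tau}. Its left hand side is $J_v(u_0,0)$, since $\psi_u=0$ on $v=0$.

View $N^\perp$ as a complex line bundle, in which multiplication by $i$ is $N\times$. With respect to a local unit section, its connection is $\mathsf D=d+i\omega$. The Gauss equation gives $d\omega=-K_GJ\,du\wedge dv$, where $K_G=k^2+\sec(N^\perp)$ is smooth up to $v=0$. Write $d\psi=\alpha\,dw+\beta\,d\bar w$. Then $J=|\alpha|^2-|\beta|^2$, and \eqref{CR} reads $\nabla N=-k(\alpha\,dw-\beta\,d\bar w)$.

We have $\nabla_u\psi_v=\nabla_v\psi_u$, and $[\nabla_u,\nabla_v]N=J\,\mathrm{Rm}(E_1,E_2)N$ for a positive orthonormal frame $E_1,E_2$ of $N^\perp$. Hence
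$$\mathsf D_{\bar w}\alpha=\mathsf D_w\beta,\qquad\mathsf D_{\bar w}(k\alpha)+\mathsf D_w(k\beta)=JV,$$
with $V$ smooth up to $v=0$. Therefore
$$\mathsf D_{\bar w}\alpha=\mathsf D_w\beta=\frac{JV-k_{\bar w}\alpha-k_w\beta}{2k}.$$
At $(u_0,0)$ we have $\alpha=-\beta\neq0$. Near this point, it follows that
$$\partial_{\bar w}\log\frac{\alpha}{\bar\beta}=-2i\,\omega(\partial_{\bar w})+JB,\qquad B=\frac1{2k}\Big(\frac{k_w}{\alpha\bar\beta}+\frac V\alpha-\frac{\bar V}{\bar\beta}\Big).$$
Applying $4\operatorname{Re}\partial_w$, we see that $f=\log|\alpha/\beta|$ satisfies
$$\Delta f=4\operatorname{Re}(JB)_w-2K_GJ,\qquad J=2|\alpha\beta|\sinh f.$$
This has the form $\Delta f+b_1f_u+b_2f_v+b_0f=0$, with bounded coefficients. Moreover, $f>0$ for $v>0$, and $f=0$ for $v=0$. Hopf's lemma gives $f_v(u_0,0)>0$, and so $J_v(u_0,0)>0$.
\end{proof}

\begin{claim}\label{c:reg}
$\sigma'(u)\neq0$ for every $u$.
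\end{claim}

\begin{proof}[Proof of Claim \ref{c:reg}]
Suppose that $\sigma'(u_0)=0$. By \eqref{tau}, $D\psi(u_0,0)=0$, so the first non-zero term in the Taylor series of $\psi$ at $(u_0,0)$ has degree $l\geq2$. This term is harmonic by \eqref{quad}, and vanishes on $v=0$. Hence it is $a\operatorname{Im}(w-u_0)^l$ for some $a\in\R^3\setminus\{0\}$.

The function $\operatorname{Im}(w-u_0)^l$ takes both signs in $v>0$, where $\psi$ has values in the closed cone $\cC$. Thus $\pm a\in\cC$, which means that $\sigma$ lies in the great circle $a^\perp$. This contradicts Claim \ref{c:curv} at any point where $\sigma'\neq0$.
\end{proof}

We can now finish. Write $\psi=v\,(\widehat x,\widehat z)$, with $\widehat x\in\R^2$ and $\widehat z\in\R$ analytic. By \eqref{tau} and Claims \ref{c:curv} and \ref{c:reg}, the vectors $\tau,\tau'$ form a basis of the plane $\sigma^\perp$, which is not vertical. So their horizontal projections $\widehat x,\widehat x_u$ are linearly independent on $v=0$. Therefore
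$$(u,v)\longmapsto(\theta,\rho)=\big(\widehat x/|\widehat x|,\ v|\widehat x|\big)$$
is an analytic local diffeomorphism along $v=0$, and maps this circle onto $\S^1\times\{0\}$. It follows that $z/\rho=\widehat z/|\widehat x|$ extends analytically in $(\theta,\rho)$ across $\rho=0$.

The function $h(x)=\lim_{t\to0^+}z(tx)/t$ is convex, because $z+C|x|^2$ is. By \eqref{sigmagamma} and Claim \ref{c:reg}, the curve $u\mapsto Dh(\theta(u,0))$ is regular. Hence $D^2h(x)$ is positive on $x^\perp$, and $z$ is conical.
\end{proof}

\section{Singular solutions in arbitrary dimension}\label{sec:high}

\begin{theorem}\label{th:high}
Let $n\geq2$ and $A\equiv0$. Then every singular solution $z$ of \eqref{MA} is conical, with body $\partial z(0)$.
\end{theorem}

\subsection{Preliminaries}

We use two classical facts.

The first is due to Caffarelli \cite{Ca1,Ca2}. Let a convex function have Monge-Amp\`ere measure between two positive multiples of the Lebesgue measure. Then its contact set with a supporting hyperplane is either a point or has no extreme points in the interior of the domain. If the function is strictly convex, it is $C^1$.

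The second is Pogorelov's estimate \cite[Section 17.6]{GiTr}, \cite[Lemma 2.1]{HTW}. If a smooth convex solution of $\det D^2f=F(x,f,Df)>0$ vanishes on the boundary of a bounded convex domain, then $|f||D^2f|\leq C$. Here $C$ depends only on $n$, $\|f\|_{C^1}$ and $\|\log F\|_{C^2}$.

We also need the case $q=0$ of Theorems 1.5 and 1.1 in \cite{JTX}. Solutions are understood in the Alexandrov sense.

\begin{quoted}[Jin, Tu and Xiong]\
\begin{enumerate}
\item Let $\phi\geq0$ be a convex solution of $\det D^2\phi=g(y,\phi,D\phi)\mathbf 1_{\{\phi>0\}}$ in a bounded convex domain, where $g$ is H\"older continuous and lies between positive constants. Suppose that $W=\{\phi=0\}$ has non-empty interior. Then, near each exposed point of $W$ in the domain, $\partial W$ is $C^2$ with positive definite second fundamental form, and $\phi$ lies between two positive multiples of $\operatorname{dist}(\cdot,W)^{(n+1)/n}$.
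\item Let $\phi\geq0$, $\phi\not\equiv0$, be a convex solution of $\det D^2\phi=\mathbf 1_{\{\phi>0\}}$ in $\R^n$, with $\{\phi=0\}$ unbounded. Then, after an affine change of variables, $\phi$ is a positive multiple of $(\frac12|y'|^2-y_n)_+^{(n+1)/n}$.
\end{enumerate}
\end{quoted}

We next prove two auxiliary lemmas. On $\R^n$, with variables $(\xi,s)\in\R^{n-1}\times\R$, set
$$\cB=\partial_s^2+\frac bs\,\partial_s,\qquad b=\frac{n+2}n.$$
The word \emph{even} will always refer to the variable $s$. Estimates of the following kind are known, see \cite{MNS} and \cite[Section 5]{HTW}, but this one has a short proof.

\begin{lemma}\label{lem:Lp}
Let $2\leq p<\infty$, and let $L=\cB+a^{ij}\partial_{\xi_i}\partial_{\xi_j}$ with $(a^{ij})$ constant and positive definite. Then $\|D^2f\|_p\leq C\|Lf\|_p$ for every even $f\in W^{2,p}(\R^n)$.
\end{lemma}

\begin{proof}
We may assume that $a^{ij}=\delta^{ij}$. Hardy's inequality gives $\|f_s/s\|_p\leq C\|f_{ss}\|_p$, so by density we may also assume that $f\in C_c^\infty$. Put $g=Lf$ and $\eta=f_s/s$. Then $s\Delta\eta+(b+2)\eta_s=g_s$. Multiply by $-s|\eta|^{p-2}\eta$ and integrate by parts:
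$$(p-1)\int s^2|\eta|^{p-2}|D\eta|^2+\frac bp\int|\eta|^p=\int g|\eta|^{p-2}\eta+(p-1)\int sg|\eta|^{p-2}\eta_s .$$
The inequalities of Young and H\"older now give $\frac bp\|\eta\|_p^2\leq\|g\|_p\|\eta\|_p+\frac{p-1}4\|g\|_p^2$. Thus $\|\eta\|_p\leq C\|g\|_p$. The Calder\'on-Zygmund inequality, applied to $\Delta f=g-b\eta$, finishes the proof.
\end{proof}

The second lemma is a form of the analytic implicit function theorem that does not require surjectivity.

\begin{lemma}\label{lem:ift}
Let $\cX,\cY$ be complex Banach spaces, and let $\cF(t,f)$ be a holomorphic map from a neighborhood of the origin in $\C^m\times\cX$ into $\cY$. Suppose that $\cL=D_f\cF(0,0)$ satisfies $\|f\|\leq C\|\cL f\|$. Let $f(t)$ be continuous for small real $t$, with $f(0)=0$ and $\cF(t,f(t))=0$. Then $f(t)$ is analytic near $t=0$.
\end{lemma}

\begin{proof}
Write $\cF=\cL f-\mathcal R(t,f)$, so that $\mathcal R$ and $D_f\mathcal R$ vanish at the origin. From $\cL f(t)=\mathcal R(t,f(t))$ and continuity we get $f(t)=O(|t|)$.

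Suppose that $f=P+O(|t|^k)$, where $P=f_1+\dots+f_{k-1}$ and $f_j$ is a homogeneous polynomial of degree $j$. Then
$$\cL(f-P)=\mathcal R(t,P)-\cL P+O(|t|^{k+1}).$$
The left hand side is $O(|t|^k)$. So the right hand side is $G_k(t)+O(|t|^{k+1})$, where $G_k$ is the part of degree $k$ of $\mathcal R(t,P(t))$. Dividing by $|t|^k$ and letting $t\to0$ along rays, we see that $G_k$ takes values in the range of $\cL$, which is closed. With $f_k=\cL^{-1}G_k$, we obtain $f=P+f_k+O(|t|^{k+1})$.

The $f_k$ obey the recursion of the usual analytic implicit function theorem, and $\cL^{-1}$ is bounded on the range of $\cL$. The same majorants therefore show that $\widehat f=\sum f_k$ converges, and $\cF(t,\widehat f(t))=0$. Finally, for small $t$,
$$\|f-\widehat f\|\leq C\|\mathcal R(t,f)-\mathcal R(t,\widehat f)\|\leq\tfrac12\|f-\widehat f\|,$$
so $f=\widehat f$.
\end{proof}

\subsection{Proof of Theorem \ref{th:high}}

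The function $z$ is strictly convex on a small closed ball $|x|\leq\rho_0$, on which $\varphi(x,z,Dz)$ lies between positive constants. Let $h$ be the support function of $W=\partial z(0)$. Then $z>h$ for $x\neq0$, and $z-h=o(|x|)$.

\begin{claim}\label{c:body}
$W$ is a convex body with $C^2$ boundary of positive curvature, and near the origin
\begin{equation}\label{growth}
c|x|^{n+1}\leq z-h\leq C|x|^{n+1},\qquad c>0.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{c:body}]
If $W$ had measure zero, then $z$ would solve \eqref{pure} in the Alexandrov sense on the whole ball, and would be $C^1$ by Caffarelli's theorem. So $W$ has interior points.

To see that $W$ is strictly convex we use an argument of Savin, as presented in \cite[Corollary 2.1]{HTW}. Choose $\ep>0$ with $z-h>\ep\rho_0$ on $|x|=\rho_0$. Given $x_0=\rho\theta$ with $\rho$ small, take $y_0\in W$ with $\langle y_0,\theta\rangle=h(\theta)$. The function $z-\langle y_0+\ep\theta,x\rangle+\ep\rho/4$ is positive at the origin and on $|x|=\rho_0$, and is at most $-\ep\rho/2$ at $x_0$. Pogorelov's estimate, on the set where it is negative, gives $|D^2z(x_0)|\leq C/|x_0|$. Hence $h(x)=\lim_{t\to0^+}z(tx)/t$ is locally $C^{1,1}$ for $x\neq0$. So every point of $\partial W$ is exposed.

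The Legendre transform $z^*(y)=\max_{|x|\leq\rho_0}(\langle x,y\rangle-z(x))$ is convex, $C^1$ and non-negative, and $\{z^*=0\}=W$. On a small convex neighborhood of $W$, it solves
$$\det D^2z^*=\frac{\mathbf 1_{\{z^*>0\}}}{\varphi\big(Dz^*,\langle y,Dz^*\rangle-z^*,y\big)}.$$
By Theorem A(1) and compactness, $\partial W$ is $C^2$ with positive curvature, and $z^*$ is comparable near $W$ to $\operatorname{dist}(\cdot,W)^{(n+1)/n}$. The Legendre transform of $a\operatorname{dist}(\cdot,W)^{(n+1)/n}$, for $a>0$, is $h+a'|x|^{n+1}$ with $a'>0$. For small $x$ the relevant suprema are attained near $W$, so \eqref{growth} follows.
\end{proof}

In particular, $h_0=h(\cdot,1)$ is $C^2$, and $D^2h_0>0$. Define $\zeta$ by \eqref{zeta}. Following \cite{HTW}, we view it as a function of $\xi$ and $s=\frac2nr^{n/2}$. Then $\zeta_r=r^{n/2-1}\zeta_s$, and the equation $\det\mathcal M=r^{n-2}\varphi$ becomes
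\begin{equation}\label{bessel}
\det\begin{pmatrix}\zeta_{ij}&\zeta_{si}\\ \zeta_{sj}&\cB\zeta\end{pmatrix}=\varphi .
\end{equation}
For $\varphi=\varphi(Dz)$ the next claim is proved in \cite{HTW}, also by a blow-up.

\begin{claim}\label{c:C2}
The even extension of $\zeta(\xi,s)$ is $C^2$ across $s=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:C2}]
Let $(\xi_k,r_k)\to(\xi_0,0)$ with $r_k>0$. Put $\lambda_k=r_k^{n/2}$ and $y_k=Dh(\xi_k,1)$. For $x=(x',x_n)$, define
$$T_kx=r_k(\lambda_kx'+x_n\xi_k,\,x_n),\qquad z_k(x)=\frac{z(T_kx)-\langle y_k,T_kx\rangle}{\lambda_k^2r_k}.$$
We have $(\det T_k)^2=(\lambda_k^2r_k)^n$ and $\lambda_k^2r_kT_k^{-1}=O(\lambda_k)$. Hence $\det D^2z_k=\varphi_k(x,z_k,Dz_k)$, where $\varphi_k$ converges smoothly on compact sets to the constant $\varphi_0=\varphi(0,0,Dh(\xi_0,1))$.

Let $Q(x')=\frac12D^2h_0(\xi_0)(x',x')$. By \eqref{growth}, a subsequence of $z_k$ converges locally uniformly in $\{x_n>0\}$ to a convex Alexandrov solution of $\det D^2z_\infty=\varphi_0$, and
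\begin{equation}\label{trap}
\frac{Q(x')}{x_n}+c\,x_n^{n+1}\leq z_\infty\leq\frac{Q(x')}{x_n}+C\,x_n^{n+1}.
\end{equation}
So, for each linear function $l$, the sublevel sets of $z_\infty-l$ are bounded, and their closures meet $\{x_n=0\}$ at most at the origin. A contact set of $z_\infty$ with more than one point would then have an extreme point in $\{x_n>0\}$. By Caffarelli's theorem, $z_\infty$ is strictly convex. Pogorelov's estimate on small sections, and the Evans-Krylov theorem \cite[Section 17.4]{GiTr}, now show that the convergence is locally $C^2$.

For $a>0$, the Legendre transform of $Q(x')/x_n+ax_n^{n+1}$ over $\{x_n>0\}$ is a positive multiple of $\Pi_+^{(n+1)/n}$, where $\Pi(y)=Q^*(y')+y_n$. By \eqref{trap}, $z_\infty^*$ lies between two such multiples. In particular, its gradient vanishes on its zero set $\{\Pi\leq0\}$. Where $z_\infty^*>0$, the supremum that defines it is attained in $\{x_n>0\}$, so $\det D^2z_\infty^*=1/\varphi_0$ there.

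Theorem A(2) thus applies to a multiple of $z_\infty^*$. It gives $z_\infty^*=\widetilde\Pi_+^{(n+1)/n}$ for a quadratic polynomial $\widetilde\Pi$. This polynomial vanishes on the paraboloid $\Pi=0$, so it is a multiple of $\Pi$. Consequently $z_\infty$ is the sum of $Q(x')/x_n$ and a multiple of $x_n^{n+1}$.

The function that corresponds to $z_k$ by \eqref{zeta} is
$$\zeta_k(\xi,s)=\lambda_k^{-2}\big(\zeta(\xi_k+\lambda_k\xi,\lambda_ks)-h_0(\xi_k)-\lambda_k\langle Dh_0(\xi_k),\xi\rangle\big).$$
We have shown that, along a subsequence, $\zeta_k\to Q(\xi)+as^2$ in $C^2$ near $(0,2/n)$. By \eqref{bessel}, $2a(1+b)\det D^2h_0(\xi_0)=\varphi_0$. So the limit depends only on $\xi_0$. Evaluating at $(0,2/n)$, we conclude that
$$\zeta_s\to0,\qquad D^2\zeta\to\begin{pmatrix}D^2h_0(\xi_0)&0\\0&2a\end{pmatrix}\qquad\text{as }(\xi,s)\to(\xi_0,0).$$
This proves the claim.
\end{proof}

\begin{claim}\label{c:tang}
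For some $d>0$, the functions $\zeta$ and $\zeta_s$ extend to continuous functions on $\{\xi\in\C^{n-1}:|\xi|<d\}\times[0,d)$ that are holomorphic in $\xi$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:tang}]
We use Angenent's parameter trick \cite{An}, localized as in \cite{EPS}. For a function $f(\xi,s)$, let $\bj f=(f,Df,D_\xi Df)$. This lists all derivatives of order at most two, except $f_{ss}$. Equation \eqref{bessel} can be written as
\begin{equation}\label{Phi}
\cB\zeta=\Phi(s,\xi,\bj\zeta):=\zeta^{ij}\zeta_{si}\zeta_{sj}+\frac{\varphi}{\det(\zeta_{ij})},\qquad(\zeta^{ij})=(\zeta_{ij})^{-1}.
\end{equation}
The arguments of $\varphi$ are given by \eqref{zeta} and \eqref{grad}, with $r=(\frac n2|s|)^{2/n}$ and $r\zeta_r=\frac n2s\zeta_s$. So \eqref{Phi} also holds for $s<0$. Near $(0,0,\bj\zeta(0))$, the function $\Phi$ is continuous, and is holomorphic in $(\xi,\bj)$. Let $\mathbf c_0$ be the value of $\Phi_\bj$ at that point. Fix $p>n$, and let $B_\delta$ be the ball of radius $\delta$ around $(\xi,s)=0$.

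\emph{Step 1: one more tangential derivative.} Since $\zeta_{si}(0)=0$, the operator $f\mapsto\cB f-\mathbf c_0\cdot\bj f$ is of the type in Lemma \ref{lem:Lp}, up to terms in $f$ and $Df$. By that lemma and Poincar\'e's inequality, if $\delta$ and $\|\mathbf c-\mathbf c_0\|_{L^\infty(B_\delta)}$ are small, then
\begin{equation}\label{apriori}
\|f\|_{W^{2,p}}\leq C\|\cB f-\mathbf c\cdot\bj f\|_p
\end{equation}
for all even $f\in W^{2,p}(\R^n)$ that vanish outside $B_\delta$. The constant $C$ does not depend on $\delta$.

By Claim \ref{c:C2}, the difference quotients $f$ of $\zeta$ in a $\xi$-direction are even, of class $C^2$, and uniformly bounded in $C^1$. They satisfy $\cB f-\mathbf c\cdot\bj f=O(1)$, with $\mathbf c$ close to $\mathbf c_0$ near the origin. Apply \eqref{apriori} to $\chi f$, where $\chi$ is an even cut-off function, and note that $\chi_s/s$ is smooth. We obtain $D_\xi\zeta\in W^{2,p}$ near the origin.

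\emph{Step 2: the linearized operator.} Consider the spaces of complex valued functions
\begin{align*}
\cX&=\{f\text{ even}:\ f,D_\xi f\in W^{2,p}(\R^n),\ f=0\text{ outside }B_\delta\},\\
\cY&=\{g:\ g,D_\xi g\in L^p(B_\delta)\}.
\end{align*}
For $f\in\cX$ we have $\bj f\in W^{1,p}$. So $\bj f$ is continuous, and $\|\bj f\|_\infty\leq C\|f\|_\cX$ with $C$ independent of $\delta$. By Hardy's inequality, $\cB:\cX\to\cY$ is bounded.

Let $\mathbf c=\Phi_\bj(s,\xi,\bj\zeta)$ and $\cL f=\cB f-\mathbf c\cdot\bj f$. Then $\cL(D_\xi f)=D_\xi(\cL f)+(D_\xi\mathbf c)\cdot\bj f$. By Step 1, $\|D_\xi\mathbf c\|_{L^p(B_\delta)}\to0$ as $\delta\to0$. Applying \eqref{apriori} to $f$ and to $D_\xi f$, we can therefore fix $\delta$ so small that
\begin{equation}\label{below}
\|f\|_\cX\leq C\|\cL f\|_\cY\qquad\text{for all }f\in\cX.
\end{equation}

\emph{Step 3: translations.} Take an even $\chi\in C_c^\infty(B_\delta)$ with $\chi=1$ on $B_{\delta/2}$. For small $t\in\R^{n-1}$, the map $\Theta_t(\xi,s)=(\xi+\chi t,s)$ is a diffeomorphism of $B_\delta$. Put $\zeta^t=\zeta\circ\Theta_t$. By Step 1, $f(t)=\zeta^t-\zeta$ belongs to $\cX$ and depends continuously on $t$.

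Under $\Theta_t$, each coordinate derivative $\partial$ pulls back to
$$\partial-\frac{\partial\chi}{1+t\cdot D_\xi\chi}\;t\cdot D_\xi .$$
Since $\chi_s/s$ is smooth, it follows that
$$(\bj\zeta)\circ\Theta_t=M_t\,\bj\zeta^t,\qquad(\cB\zeta)\circ\Theta_t=\cB\zeta^t+\mathbf m_t\cdot\bj\zeta^t .$$
The matrix $M_t$ and the vector $\mathbf m_t$ are smooth in $(\xi,s)$ and holomorphic in $t$, with $M_0=\mathrm{Id}$ and $\mathbf m_0=0$. So $\cF(t,f(t))=0$, where
$$\cF(t,f)=\cB(\zeta+f)+\mathbf m_t\cdot\bj(\zeta+f)-\Phi\big(s,\xi+\chi t,M_t\,\bj(\zeta+f)\big).$$

For small $(t,f)\in\C^{n-1}\times\cX$, the last term is bounded in $L^\infty$, its $\xi$-derivatives are bounded in $L^p$, and it is holomorphic in $(t,f)$ at each point of $B_\delta$. Hence $\cF$ is a holomorphic map into $\cY$, and $D_f\cF(0,0)=\cL$. By \eqref{below} and Lemma \ref{lem:ift}, $f(t)$ extends holomorphically to small complex $t$, with values in $\cX\subset C^1$. For $|s|<\delta/2$ we have $\zeta(t,s)=\zeta^t(0,s)$ and $\zeta_s(t,s)=\zeta^t_s(0,s)$. The claim follows.
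\end{proof}

By Claim \ref{c:tang}, $h_0$ is analytic near $0$. Since $\zeta_r=r^{n/2-1}\zeta_s$ and $n\geq2$, the function $\zeta$ satisfies the hypotheses of Lemma \ref{lem:fuchs}(2). So it is analytic in $(\xi,r)$ near $(0,0)$. After a rotation, this applies around every direction. Together with Claim \ref{c:body}, it shows that $W\in\cW$ and that $z$ is conical with body $W$. This proves Theorem \ref{th:high}. \hfill$\Box$

\section{Classification of isolated singularities}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{mainpde}]
The functions in the statement are exactly the singular solutions of \eqref{MA} with $A\equiv0$. By Theorem \ref{th:high}, each of them is conical with body $\partial z(0)\in\cW$. By Theorem \ref{th:cauchy}, each $W\in\cW$ arises from exactly one germ.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $y\mapsto(-y,1)/\sqrt{1+|y|^2}$ is an analytic diffeomorphism from $\R^n$ onto the open upper hemisphere, and it takes straight lines to great circles. So it identifies the boundaries of the bodies in $\cW$ with the elements of $\cA_2$ contained in that hemisphere.

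We start with existence, for arbitrary $M$. Given $\sigma\in\cA_2$, rotate the coordinates so that $\sigma$ lies in the open upper hemisphere, and let $W\in\cW$ be the corresponding body. By \eqref{sigmagamma}, the graph of the solution given by Theorem \ref{th:cauchy} is an element of $\cA_1$ with limit unit normal $\sigma$.

Now assume (a) or (b), and let $\Sigma\in\cA_1$. By Lemma \ref{lem:graph}, after a rotation $\Sigma$ is the graph of a singular solution $z$. This solution is conical, by Theorem \ref{th:two} in case (a) and by Theorem \ref{th:high} in case (b). Its limit gradient is then the boundary of a body in $\cW$, and so $\sigma\in\cA_2$.

Finally, let $\Sigma_1,\Sigma_2\in\cA_1$ have the same limit unit normal. The cone $\cC$ depends only on $\sigma$. Hence both are graphs in the same coordinates, of conical solutions to the same equation \eqref{MA}. By \eqref{sigmagamma}, these solutions have the same body. By Theorem \ref{th:cauchy}, $\Sigma_1=\Sigma_2$ near $p_0$.
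\end{proof}

\begin{remark}
In a three-manifold of non-constant curvature, prescribing the intrinsic curvature is different from prescribing the extrinsic one as a function of the point. Theorem \ref{main} covers both problems. Indeed, let $\mathcal G$ be an analytic function on $M^3$ such that $\mathcal G(p_0)$ exceeds all the sectional curvatures at $p_0$. By the Gauss equation, the choice $\cK(q,N)=\mathcal G(q)-\sec(N^\perp)$ classifies the embedded isolated singularities of Gaussian curvature $\mathcal G$.
\end{remark}

\begin{remark}
Under (a) or (b), an isometry that fixes $p_0$ and preserves $\cK$ and $\sigma$ must preserve the germ $\Sigma$. For instance, in a space form with $\cK$ constant, a singularity whose limit unit normal is a round sphere is rotational.
\end{remark}

\begin{remark}
When $n\geq3$ and $M$ does not have constant curvature, we have proved only the existence part of Theorem \ref{main}. The full statement would follow if every singular solution of \eqref{MA} were known to be conical. We leave this open.
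\end{remark}

\end{document}
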